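\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}

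\title[A zero-free half-plane for Gauss sum twists]{A Zero-Free Half-Plane for Gauss Sum Twists of Automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Euler product of any cusp form on $\GL_2$, twisted by Gauss sums of any fixed order $n\ge3$, has a zero-free half-plane. We also show that the extended Riemann hypothesis implies the Lindel\"of bound for Kubota's Dirichlet series in a fixed strip.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}

Building on Vinogradov \cite{Vin}, Korobov \cite{Kor} and Ford \cite{Ford}, Khale \cite{Khale} showed that a Dirichlet $L$-function modulo $q\ge3$ has no zero $\sigma+it$ with
\begin{equation}\label{eq:VK}
\sigma\ge1-\frac{1}{10.5\log q+61.5(\log|t|)^{2/3}(\log\log|t|)^{1/3}},\qquad |t|\ge10.
\end{equation}
In degree one, \eqref{eq:VK} has been superseded, first by the half-plane $\sigma>7/8$ of \cite{OAI} and then by the Alp\"oge--Claude proof of the Riemann hypothesis for Dirichlet $L$-functions (see \cite{Banks}). For a general cusp form on $\GL_2$, such as the one attached to an elliptic curve without complex multiplication, the widest known region is still the classical one,
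\begin{equation}\label{eq:classical}
\sigma\ge1-\frac{c}{\log(|t|+3)};
\end{equation}
see \cite{Sono,Thorner}. The natural next goal is to widen \eqref{eq:classical}, and we do not achieve this. We prove instead that a full half-plane is free of zeros once the Satake parameters are multiplied by Gauss sums.

Let $n\ge3$, and let $K$ be a number field containing the $n$-th roots of unity. For ideals $\fa$ coprime to a fixed finite set $S$ of primes, let $g(\fa)$ be the normalized Gauss sum of order $n$, defined in Section \ref{sec:char}. If the prime $\fp$ has a generator $\varpi$ sufficiently close to $1$ at the primes in $S$, then
\[
g(\fp)=\N\fp^{-1/2}\sum_{x\bmod\fp}\Big(\frac{x}{\fp}\Big)_n e^{2\pi i\,\mathrm{Tr}(x/\varpi)}.
\]
For a unitary cuspidal automorphic representation $\pi$ of $\GL_d(\mathbb{A}_K)$ with Satake parameters $\alpha_j(\fp)$, put
\[
L_g(s,\pi)=\prod_{\fp}\prod_{j=1}^d\big(1-\alpha_j(\fp)g(\fp)\N\fp^{-s}\big)^{-1},\qquad s=\sigma+it,\quad\sigma>1,
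\]
where $\fp$ runs over the primes outside $S$ at which $\pi$ is unramified.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $d=2$. Then $L_g(s,\pi)$ continues holomorphically to, and has no zeros in, the half-plane
\[
\sigma>1-\frac{1}{2n^2+2}.
\]
If $n=d=3$, the same is true in the half-plane $\sigma>49/50$.
\end{theorem}

Theorem \ref{thm:main} is unconditional, and in particular does not assume the Ramanujan conjecture. No functional equation is known for $L_g(s,\pi)$. The substance of the theorem is a prime number theorem with a power saving, of which the following is the simplest case.

\begin{corollary}\label{cor:E}
Let $E/\Q$ be an elliptic curve without complex multiplication, with Frobenius traces $a_p$. Let $V$ be smooth and supported in $[1,2]$. For $x\ge2$ and $\eps>0$,
\[
\sum_p\frac{a_p}{\sqrt p}\cdot\frac1{\sqrt p}\sum_{y\bmod p}e^{2\pi iy^3/p}\cdot V\Big(\frac px\Big)\log p\ll_{E,V,\eps}x^{19/20+\eps}.
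\]
\end{corollary}

For $d=1$, power savings in sums of Gauss sums over primes are due to Heath-Brown and Patterson \cite{HBP} and Patterson \cite{Pat}, with refinements in \cite{HB00,DR}. These works depend on Kubota's series
\[
D(s,\xi)=\sum_{\fa}g(\fa)\xi(\fa)\N\fa^{-s},
\]
whose continuation comes from metaplectic Eisenstein series. When $n=3$ and $d=2$, the corresponding series is essentially a Rankin--Selberg convolution with the cubic theta function (compare \cite{BFH}). In the remaining cases of Theorem \ref{thm:main} we know of no such interpretation, and our proof uses no metaplectic forms.

The same method applies to very short sums. The strength of \eqref{eq:VK} comes from cancellation in $\sum_{m\le x}m^{it}$ when $x=|t|^{o(1)}$, whereas the functional equation of $D(s,\xi)$ gives cancellation only when $x$ exceeds a fixed power of the conductor. Write ERH for the assertion that every Dedekind zeta function satisfies the Riemann hypothesis. Proofs of ERH have been announced in the preprints \cite{ERH1,ERH2}; we keep it as an explicit hypothesis.

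\begin{theorem}\label{thm:ERH}
Assume ERH. Let $\xi$ be a ray class character modulo $\ff$, let $t$ be real, and put $T=\N\ff\,(|t|+3)$. If $\xi^n$ is nonprincipal, then
\begin{equation}\label{eq:lindelof}
D(\sigma+it,\xi)\ll_\eps T^\eps,\qquad\sigma\ge1-\frac1{2n}+\eps,
\end{equation}
and for all $x\ge2$,
\begin{equation}\label{eq:shortprimes}
\sum_{\N\fp\le x}g(\fp)\xi(\fp)\N\fp^{-it}\log\N\fp\ll x^{1-\frac1{2n}}(\log xT)^3.
\end{equation}
If $\xi^n$ is principal, then \eqref{eq:lindelof} holds for $|t|\ge1$, with a constant that may depend on $\xi$.
\end{theorem}

Thus \eqref{eq:shortprimes} is nontrivial as soon as $x\ge(\log T)^{6n+\eps}$.

Both theorems rest on Lemma \ref{lem:key}. We place a sum of Gauss sums in the family of its twists by $n$-th power residue symbols, where it recurs at every $n$-th power. Poisson summation then removes the Gauss sums from the mean square over the family. These devices are not new. The Poisson step comes from the large sieve inequalities of Heath-Brown \cite{HB00} and Blomer, Goldmakher and Louvel \cite{BGL}. Enlarging a family by powers was used by Li \cite{Li}, and de Faveri \cite{dF} isolates the contribution of the $n$-th powers to the large sieve. The manuscripts \cite{OAI} use information about Gauss sums to control $L$-functions, and our argument runs in the opposite direction.

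\section{Notation and Preliminaries}

\subsection{Preliminaries on power residue characters}\label{sec:char}
Let $D_K$ be the absolute value of the discriminant of $K$. Fix a finite set $S$ of prime ideals that contains the divisors of $nD_K$ and is so large that the ring of $S$-integers has class number one. Let $\I$ be the set of integral ideals coprime to $S$.

We use the family of characters of \cite{FF,FHL}, as described in \cite[Section 2]{dF}. The construction provides an ideal $\fc$ whose prime divisors are the members of $S$. For each $\fa\in\I$ it provides a class $m_\fa\in K^\times/K^{\times n}$ whose valuations outside $S$ agree with those of $\fa$ modulo $n$. Let $\chi_\fa$ be the Hecke character given by the symbol $(\frac{m_\fa}{\cdot})_n$. Let $R$ be the quotient of the ray class group modulo $\fc$ by its $n$-th powers, and let $[\fa]\in R$ be the class of $\fa$. The following hold.
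\begin{enumerate}
\item[(a)] We have $\chi_{\fa\fb}=\chi_\fa\chi_\fb$ and $\chi_\fa^n=1$. The conductor of $\chi_\fa$ is a divisor of $\fc$ times the product of the primes $\fp$ with $n\nmid v_\fp(\fa)$.
\item[(b)] The local components of $\chi_\fa$ at the primes in $S$ depend only on $[\fa]$, and those at infinity are trivial.
\item[(c)] For coprime $\fa,\fb\in\I$, we have $\chi_\fa(\fb)=\omega([\fa],[\fb])\chi_\fb(\fa)$, where $|\omega|=1$.
\end{enumerate}
When we evaluate $\chi_\fa$ at an arbitrary integral ideal, we mean the completely multiplicative function with $\chi_\fa(\fp)=0$ for $\fp\mid\fa$ and $\chi_\fa(\fp)=1$ for $\fp\in S$. Then (c) holds for all $\fa,\fb\in\I$.

Let $\psi$ be the standard additive character of $\mathbb{A}_K/K$. For squarefree $\fa\in\I$ we define $g(\fa)$ as a product of local root numbers,
\[
g(\fa)=\prod_{\fp\mid\fa}\epsilon(\tfrac12,\chi_{\fa,\fp},\psi_\fp),
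\]
so that $|g(\fa)|=1$. For all other ideals we put $g(\fa)=0$. The next lemma is standard, and we prove it in Appendix \ref{app}.

\begin{lemma}\label{lem:gauss}
For all $\fa,\fb\in\I$,
\begin{equation}\label{eq:twisted}
g(\fa\fb)=g(\fa)g(\fb)\chi_\fa(\fb)\chi_\fb(\fa).
\end{equation}
If $\fa,\fb$ are squarefree and coprime and $[\fa]=[\fb]$, then $\fh\mapsto\overline{\chi_\fa(\fh)}\chi_\fb(\fh)$ is a primitive Hecke character of conductor $\fa\fb$. Its root number is $\nu([\fa])\overline{g(\fa)}g(\fb)$ for a function $\nu$ on $R$ with $|\nu|=1$.
\end{lemma}

The following fact is needed only for the last sentence of Theorem \ref{thm:ERH}. For a fixed ray class character $\xi$, the series $D(s,\xi)$ continues to $\sigma>1/2$ with at most a simple pole at $s=\frac12+\frac1n$, and it grows at most polynomially in $|t|$ for $\sigma\ge\frac12+\eps$. See \cite{KP,Pat}.

\subsection{Preliminaries on automorphic $L$-functions}
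Let $\pi$ be unitary cuspidal on $\GL_d(\mathbb{A}_K)$ with $d\in\{2,3\}$. The function $L(s,\pi)=\sum\lambda_\pi(\fa)\N\fa^{-s}$ is entire, and its local parameters satisfy $|\alpha_j(\fp)|\le\N\fp^{1/2}$ at every prime; see \cite[Section 4]{Thorner}. Let $\fn$ be the product of the primes that lie in $S$ or ramify in $\pi$. For $\fp\nmid\fn$, unitarity shows that each elementary symmetric function of the $\alpha_j(\fp)$ has modulus $1$ or $|\lambda_\pi(\fp)|$. Hence
\begin{equation}\label{eq:satake}
|\alpha_j(\fp)|\le2+|\lambda_\pi(\fp)|\qquad(\fp\nmid\fn).
\end{equation}
Let $\lambda^*_\pi$ be the restriction of $\lambda_\pi$ to the squarefree ideals coprime to $\fn$. Rankin--Selberg theory \cite{JS} gives
\begin{equation}\label{eq:RS}
\sum_{\N\fa\le x}|\lambda_\pi^*(\fa)|^2\ll_\pi x.
\end{equation}

Let $\Pi=\pi\otimes\chi$, where $\chi$ has finite order and conductor $\ff$. By \cite{BH}, the analytic conductor of $\Pi$ at $\frac12+it$ is $\ll_\pi\N\ff^d(1+|t|)^{d[K:\Q]}$. If $Y^2$ is at least a constant multiple of this quantity, then the approximate functional equation \cite[Theorem 1]{Harcos} and partial summation give
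\begin{equation}\label{eq:AFE}
L(\tfrac12+it,\Pi)\ll\int_1^\infty\Big|\sum_{\N\fa\le y}\frac{\lambda_\Pi(\fa)}{\N\fa^{1/2+it}}\Big|\Big(1+\frac yY\Big)^{-10}\frac{dy}{y}.
\end{equation}

\subsection{Estimates for character sums}
Put
\[
\Theta(U,Y)=U+Y+U^{1-1/n}Y^{2/n}+U^{2/n}Y^{1-1/n}.
\]
De Faveri \cite[Theorem 1.1]{dF} proved that if $\fu,\fb$ run over the $n$-th power free ideals in $\I$, then for all $U,Y\ge1$ and all complex numbers $z_\fb$,
\begin{equation}\label{eq:LS}
\sum_{\N\fu\le U}\Big|\sum_{\N\fb\le Y}z_\fb\chi_\fu(\fb)\Big|^2\ll(UY)^\eps\,\Theta(U,Y)\|z\|_2^2.
\end{equation}
If both variables are squarefree, then \eqref{eq:LS} also holds with $U+Y+(UY)^{2/3}$ in place of $\Theta(U,Y)$, for characters of any order at least $2$ \cite{BGL,GL}.

\begin{lemma}\label{lem:bilinear}
For $M,N\ge1$ and all complex numbers $y_\fa,z_\fb$,
\[
\sum_{\N\fa\le M}\sum_{\N\fb\le N}y_\fa z_\fb\,g(\fa\fb)\ll(MN)^\eps\big(M+N+(MN)^{2/3}\big)^{1/2}\|y\|_2\|z\|_2.
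\]
\end{lemma}

\begin{proof}
Only squarefree $\fa,\fb\in\I$ contribute. After splitting into classes, \eqref{eq:twisted} and (c) replace $g(\fa\fb)$ by $\chi_\fa(\fb)^2$. Let $n'=n/\gcd(2,n)\ge2$. Then $\chi_\fa^2$ is the $n'$-th power residue character of $m_\fa$, for a suitable complex embedding of the $n'$-th roots of unity. It therefore differs from the corresponding member of the family of order $n'$ by a character of order dividing $n'$ that is unramified outside $S$. There are finitely many such characters. Split the sum over $\fa$ accordingly, and apply Cauchy--Schwarz and the large sieve of order $n'$.
\end{proof}

\subsection{Notation}
Implied constants may depend on $K$, $n$, the data of Section \ref{sec:char}, $\pi$ and $\eps$, and the value of $\eps$ may change between estimates. A \emph{weight} is a smooth function $V$ supported in $[1,2]$. We write $\|V\|_B=\max_{j\le B}\|V^{(j)}\|_\infty$, so that the Mellin transform of $V$ is $\ll_B\|V\|_B(1+|\mathrm{Im}\,s|)^{-B}$ in fixed vertical strips.

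Fix a weight $V_0$ with $\sum_{j\in\mathbb{Z}}V_0(y/X_j)=1$ for $y>0$, where $X_j=2^{j/2}$. With $V_s(y)=y^{-s}V_0(y)$, we have
\begin{equation}\label{eq:partition}
\sum_\fa b(\fa)\N\fa^{-s}=\sum_jX_j^{-s}\sum_\fa b(\fa)V_s\Big(\frac{\N\fa}{X_j}\Big).
\end{equation}
Hence a bound $\sum b(\fa)V(\N\fa/X)\ll\|V\|_BX^{\theta+\eps}$ for all weights continues the left side holomorphically to $\sigma>\theta$.

\section{General Results}

Let $\lambda$ be a multiplicative function supported on the squarefree ideals in $\I$. For $\fq,\fr,\fu\in\I$, a ray class character $\eta$ modulo $\fc\fq$, and a weight $V$, write
\[
S_\fu(Z)=S_\fu(Z;V,\eta,\fr)=\sum_{(\fa,\fr)=1}\lambda(\fa)\eta(\fa)\chi_\fu(\fa)V\Big(\frac{\N\fa}{Z}\Big).
\]
The following theorem converts a mean value estimate for these sums into cancellation against Gauss sums.

\begin{theorem}\label{thm:general}
Let $X\ge2$, $A\ge1$, $0\le\kappa\le1$ and $B\in\mathbb{N}$. Suppose that $\sum_{\N\fa\le x}|\lambda(\fa)|^2\le A_0x$ for $x\ge1$. Suppose also that
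\begin{equation}\label{eq:hyp}
\sum_{\fu\in\I,\ \N\fu\le U}|S_\fu(Z;V,\eta,\fr)|^2\le A\|V\|_B^2\,Z\,(U\N\fq)^{1+\kappa}
\end{equation}
for all weights $V$, all $U\ge1$ and $\frac12\le Z\le X$, all $\fq,\fr$ of norm at most $2X$, and all $\eta$ modulo $\fc\fq$ with $\eta^n$ principal. Then for every weight $V$ and every $\eps>0$,
\[
\sum_\fa\lambda(\fa)g(\fa)V\Big(\frac{\N\fa}{X}\Big)\ll_{A_0,B,\eps}\|V\|_B\,X^{1/2}\big(AX^{1+2\kappa}\big)^{\vartheta+\eps},\qquad\vartheta=\frac{n-1}{2n(1+\kappa)}.
\]
\end{theorem}

For fixed $A$, this saves a power of $X$ precisely when $\kappa<1/(n-2)$. In Section \ref{sec:mean} we verify \eqref{eq:hyp} with $\kappa$ arbitrarily close to
\begin{equation}\label{eq:kappa}
\kappa_0=\frac1n\quad(d=2),\qquad\kappa_0=\frac23\quad(d=n=3).
\end{equation}
We first deduce the main results.

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:general} and Lemma \ref{lem:mean}]
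Let $B=2[K:\Q]+2$, let $V$ be a weight with $\|V\|_B\le1$, and let $X$ be large. Put
\[
\phi(\fa)=\lambda^*_\pi(\fa)g(\fa)V(\N\fa/X).
\]
Let $\theta$ be $1-1/(2n^2+2)$ if $d=2$, and $49/50$ if $d=n=3$. We claim that
\begin{equation}\label{eq:PNT}
\sum_\fa\Lambda(\fa)\phi(\fa)\ll X^{\theta+\eps}.
\end{equation}

Let $1\le Y\le X^{1/3}$, and use the subscripts $\le$ and $>$ to restrict a function to norms at most $Y$ and greater than $Y$. On the support of $\phi$, Vaughan's identity reads
\[
\Lambda=\mu_\le*\log\N-\mu_\le*\Lambda_\le*1+\mu_>*\Lambda_>*1.
\]
The sum in \eqref{eq:PNT} therefore splits into linear sums, of total size
\begin{equation}\label{eq:typeI}
\ll X^\eps\sum_{j=0}^1\sum_{\N\fm\le Y}\Big|\sum_\fa\phi(\fm\fa)(\log\N\fa)^j\Big|,
\end{equation}
and bilinear sums $\sum y_\fa z_\fb\phi(\fa\fb)$ with $y_\fa,z_\fb\ll X^\eps$ and $Y\le\N\fa,\N\fb\le2X/Y$. The latter include the part of the middle term in which the argument of $\mu_\le*\Lambda_\le$ has norm greater than $Y$.

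Consider the bilinear sums. Since $g$ is supported on squarefree ideals, we may replace $\lambda^*_\pi(\fa\fb)$ by $\lambda^*_\pi(\fa)\lambda^*_\pi(\fb)$. Split into dyadic ranges and separate the variables in $V$ by Mellin inversion. By Lemma \ref{lem:bilinear} and \eqref{eq:RS}, these sums contribute
\begin{equation}\label{eq:typeII}
\ll X^{1/2+\eps}\big(X/Y+X^{2/3}\big)^{1/2}\ll X^{1+\eps}Y^{-1/2}.
\end{equation}

For the linear sums, \eqref{eq:twisted} and (c) give
\[
\lambda^*_\pi(\fm\fa)g(\fm\fa)=\lambda^*_\pi(\fm)g(\fm)\,\omega([\fa],[\fm])\,\lambda^*_\pi(\fa)\chi_\fm(\fa)^2g(\fa).
\]
Expand $\omega(\cdot,[\fm])$ in characters $\rho$ of $R$. We apply Theorem \ref{thm:general} to $\lambda=\lambda^*_\pi\rho\chi_\fm^2$, with $X/\N\fm$ in place of $X$, absorbing the logarithm into the weight. The character $\eta\rho\chi_\fm^2$ has modulus $\fc\fq\fm$, and $d/2\le1+\kappa_0$. So Lemma \ref{lem:mean} gives \eqref{eq:hyp} with $\kappa=\kappa_0+\eps$ and $A\ll X^\eps\N\fm^{d/2}$. The inner sum in \eqref{eq:typeI} is therefore
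\[
\ll X^\eps|\lambda^*_\pi(\fm)|\,(X/\N\fm)^{1-\delta}\N\fm^\beta,
\]
where
\[
(\delta,\beta)=\Big(\frac1{n(n+1)},\frac{n-1}{2(n+1)}\Big)\quad(d=2),\qquad(\delta,\beta)=\Big(\frac1{30},\frac3{10}\Big)\quad(d=n=3).
\]
By \eqref{eq:RS}, the linear sums contribute $\ll X^{1-\delta+\eps}Y^{\delta+\beta}$. This equals \eqref{eq:typeII} when $Y=X^{\delta/(\delta+\beta+1/2)}$, that is, when $Y=X^{1/(n^2+1)}$ in the first case and $Y=X^{1/25}$ in the second. This proves \eqref{eq:PNT}.

By \eqref{eq:PNT} and \eqref{eq:partition}, the series $\sum_\fp\lambda^*_\pi(\fp)g(\fp)(\log\N\fp)\N\fp^{-s}$ continues holomorphically to $\sigma>\theta$. Integrating, so does $\sum_\fp\lambda^*_\pi(\fp)g(\fp)\N\fp^{-s}$. The difference between this series and $\log L_g(s,\pi)$ is a sum over higher prime powers. It converges absolutely for $\sigma>1/2$, by \eqref{eq:satake}, \eqref{eq:RS} and the bound $|\alpha_j(\fp)|\le\N\fp^{1/2}$. Thus $L_g(s,\pi)$ is the exponential of a holomorphic function in $\sigma>\theta$.
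\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:E}]
Take $n=3$, $K=\Q(\sqrt{-3})$, $S=\{(\sqrt{-3})\}$ and $m_{(c)}=c$ for $c\equiv1\pmod 3$. Then $g$ is the classical normalized cubic Gauss sum. The sum over $y$ vanishes if $p\not\equiv1\pmod3$, and it equals $\sqrt p\,(g(\fp)+g(\bar\fp))$ if $p$ splits as $\fp\bar\fp$; see \cite{HBP}. By modularity and quadratic base change, $E$ gives a cuspidal $\pi$ over $K$ with $\lambda_\pi(\fp)=\lambda_\pi(\bar\fp)=a_p/\sqrt p$ at the split primes of good reduction. Apply \eqref{eq:PNT}, noting that the remaining primes contribute $O(x^{1/2+\eps})$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lindelof}, assuming Theorem \ref{thm:general} and Lemma \ref{lem:meanERH}]
Take $\lambda(\fa)=\mu(\fa)^2\xi(\fa)\N\fa^{-it}$. Suppose first that $\xi^n$ is nonprincipal. Lemma \ref{lem:meanERH} gives \eqref{eq:hyp} with $B=2$, $\kappa=\eps$ and $A\ll(TX)^\eps$. Hence
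\begin{equation}\label{eq:short}
\sum_\fa g(\fa)\xi(\fa)\N\fa^{-it}V\Big(\frac{\N\fa}X\Big)\ll\|V\|_BX^{1-\frac1{2n}}(TX)^\eps.
\end{equation}
Now \eqref{eq:lindelof} follows from \eqref{eq:partition}, applied to $b=\lambda g$ at the real point $s=\sigma$.

Suppose next that $\xi^n$ is principal and $|t|\ge1$. Choose an integer $B_0\ge1$ such that $D(s,\xi)\ll_\xi(1+|\mathrm{Im}\,s|)^{B_0}$ on the line $\mathrm{Re}\,s=\frac12+\frac1{2n}$, and let $B=nB_0+2$. If $X\le|t|^{2B}$, then the second term in Lemma \ref{lem:meanERH} is at most the first, and \eqref{eq:short} follows as before. If $X>|t|^{2B}$, then moving the contour to this line bounds the left side of \eqref{eq:short} by
\[
\ll_\xi\|V\|_B\big(X^{\frac12+\frac1n}+X^{\frac12+\frac1{2n}}|t|^{B_0}\big)\ll\|V\|_BX^{\frac12+\frac1n}.
\]
Since $\frac12+\frac1n\le1-\frac1{2n}$, the bound \eqref{eq:short} holds for every $X$.
\end{proof}

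\section{Basic Estimates for Twisted Sums}\label{sec:mean}

\begin{lemma}\label{lem:mean}
Let $d=2$ or $d=n=3$. Let $\lambda=\lambda^*_\pi$, let $B=2[K:\Q]+2$, and let $\kappa_0$ be as in \eqref{eq:kappa}. For $\eta$ modulo $\fc\fq$, $U\ge1$ and $Z\ge\frac12$,
\[
\sum_{\fu\in\I,\ \N\fu\le U}|S_\fu(Z;V,\eta,\fr)|^2\ll\|V\|_B^2\,(ZU\N\fq\fr)^\eps\,Z\,U^{1+\kappa_0}\N\fq^{d/2}.
\]
\end{lemma}

\begin{proof}
Let $\Pi_\fu$ be the twist of $\pi$ by the primitive character inducing $\eta\chi_\fu$. Define $h$ by
\[
\sum_{(\fa,\fr)=1}\frac{\lambda(\fa)\eta(\fa)\chi_\fu(\fa)}{\N\fa^s}=L(s,\Pi_\fu)\sum_\fk\frac{h(\fk)}{\N\fk^s}.
\]
At a prime $\fp\nmid\fn\fq\fr\fu$, the Euler factor of the last series is a polynomial in $\N\fp^{-s}$ of degree at most $d+1$. It has no linear term, and its coefficients are $O(1+|\lambda_\pi(\fp)|^2)$. At the other primes it is the reciprocal of the local factor of $L(s,\Pi_\fu)$. By \eqref{eq:RS}, it follows that $\sum|h(\fk)|\N\fk^{-1/2-\eps}\ll\N(\fq\fr\fu)^\eps$. We have
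\[
S_\fu(Z)=\sum_{\N\fk\le2Z}h(\fk)\sum_\fa\lambda_{\Pi_\fu}(\fa)V\Big(\frac{\N\fa\fk}Z\Big).
\]
Mellin inversion on the critical line now gives
\begin{equation}\label{eq:SbyL}
S_\fu(Z)\ll\|V\|_B(Z\N\fq\fr\fu)^\eps Z^{1/2}\int_{-\infty}^\infty|L(\tfrac12+i\tau,\Pi_\fu)|\frac{d\tau}{(1+|\tau|)^B}.
\end{equation}
By Cauchy--Schwarz and the choice of $B$, it suffices to show that
\begin{equation}\label{eq:second}
\sum_{\N\fu\le U}|L(\tfrac12+i\tau,\Pi_\fu)|^2\ll U^{1+\kappa_0+\eps}J^{1+\eps},\qquad J=\N\fq^{d/2}(1+|\tau|)^{d[K:\Q]/2}.
\end{equation}
The representation $\Pi_\fu$ depends only on the $n$-th power free part of $\fu$, and $\sum_\fv\N\fv^{-n}$ converges. We may therefore restrict \eqref{eq:second} to $n$-th power free $\fu$.

Apply \eqref{eq:AFE} with $Y=U^{d/2}J$. Write $\fa=\fa_0\fa_1$, where $\fa_1$ is the product of the primes $\fp\nmid\fn\fq$ that divide $\fa$ exactly once. Then $\lambda_{\Pi_\fu}(\fa_1)=\lambda(\fa_1)\eta(\fa_1)\chi_\fu(\fa_1)$. Indeed, if a prime $\fp\nmid\fn\fq$ divides $\fu$, then $\chi_\fu$ is ramified at $\fp$, and both sides vanish when $\fp\mid\fa_1$.

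Next, $|\lambda_{\Pi_\fu}(\fp^k)|\le(k+1)^2r_\fp^k$, where $r_\fp=\N\fp^{1/2}$ if $\fp\mid\fn\fq$ and $r_\fp=\max_j|\alpha_j(\fp)|$ otherwise. Let $m(\fa_0)$ be the resulting multiplicative majorant, which is independent of $\fu$. Every prime $\fp\nmid\fn\fq$ that divides $\fa_0$ does so at least twice. Hence \eqref{eq:satake} and \eqref{eq:RS} give
\[
\sum_{\N\fa_0\le y}m(\fa_0)\N\fa_0^{-1/2}\ll(y\N\fq)^\eps.
\]
Use Minkowski's inequality in $\fa_0$, and apply \eqref{eq:LS} and \eqref{eq:RS} to the sum over $\fa_1$. This gives
\[
\Big(\sum_{\fu}\Big|\sum_{\N\fa\le y}\frac{\lambda_{\Pi_\fu}(\fa)}{\N\fa^{1/2+i\tau}}\Big|^2\Big)^{1/2}\ll(yU\N\fq)^\eps\,\Theta(U,y)^{1/2}.
\]
Since $\Theta(U,y)\le(1+y/Y)\Theta(U,Y)$, Minkowski's inequality in $y$ bounds the sum in \eqref{eq:second} by $O(Y^\eps\Theta(U,Y))$. Finally,
\[
\Theta(U,Y)\le J\,\Theta(U,U^{d/2})\ll JU^{1+\kappa_0}.\qedhere
\]
\end{proof}

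Under ERH, the $L$-function of every ray class character $\chi$ satisfies the Riemann hypothesis, because it is a factor of the Dedekind zeta function of an abelian extension. We use two standard consequences \cite[Section 5.7]{IK}. If $\chi$ has modulus $\fm$, then
\begin{equation}\label{eq:GLH}
L(\tfrac12+i\tau,\chi)\ll(\N\fm(|\tau|+3))^\eps.
\end{equation}
If in addition $\chi$ is nonprincipal, then for $x\ge2$,
\begin{equation}\label{eq:GRHprimes}
\sum_{\N\fp\le x}\chi(\fp)\N\fp^{-i\tau}\log\N\fp\ll x^{1/2}\log^2\big(x\N\fm(|\tau|+3)\big).
\end{equation}

\begin{lemma}\label{lem:meanERH}
Assume ERH. Let $\xi,t,T$ be as in Theorem \ref{thm:ERH}, and let $\lambda(\fa)=\mu(\fa)^2\xi(\fa)\N\fa^{-it}$ on $\I$. If $\eta^n$ is principal and $B\ge2$, then
\[
S_\fu(Z;V,\eta,\fr)\ll_B\|V\|_B(TZ\N\fq\fr\fu)^\eps\Big(Z^{1/2}+\frac{Z}{(1+|t|)^B}\Big).
\]
The second term may be omitted if $\xi^n$ is nonprincipal.
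\end{lemma}

\begin{proof}
Repeat the proof of \eqref{eq:SbyL} with $L(s+it,\chi)$ in place of $L(s,\Pi_\fu)$, where $\chi$ is the primitive character inducing $\xi\eta\chi_\fu$. Then apply \eqref{eq:GLH}. A pole is crossed only if $\chi$ is trivial, which forces $\xi^n$ to be principal. The pole lies at $s=1-it$ and gives the second term.
\end{proof}

\section{An Inequality for Sums of Gauss Sums}

We first record Poisson summation in the form we need. The field $K$ is totally complex, say of degree $2r$. Put
\[
G(s)=D_K^{1/2-s}(2\pi)^{r(2s-1)}\,\Gamma(1-s)^r\,\Gamma(s)^{1-r}.
\]
This function is holomorphic for $\mathrm{Re}\,s<1$. By Stirling's formula, $G(-c+i\tau)\ll e^{-|\tau|}$ uniformly for $0\le c\le2$.

\begin{lemma}\label{lem:poisson}
There are constants $c_0,c_1$, depending only on $K$, with the following property. Let $\chi$ be a primitive Hecke character of finite order, with conductor $\ff$ and root number $W(\chi)$. For $Y>0$ and $0<c\le2$,
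\[
\sum_\fh\chi(\fh)e^{-\N\fh/Y}=\mathbf{1}_{\chi=1}(c_1Y+c_0)+\frac{W(\chi)}{2\pi i}\int_{(-c)}G(s)Y^s\N\ff^{1/2-s}\sum_\fu\frac{\overline{\chi}(\fu)}{\N\fu^{1-s}}\,ds,
\]
where $\fh$ and $\fu$ run over all nonzero integral ideals.
\end{lemma}

\begin{proof}
The left side equals $\frac1{2\pi i}\int_{(2)}\Gamma(s)L(s,\chi)Y^s\,ds$. Hecke's functional equation states that
\[
\Gamma(s)L(s,\chi)=W(\chi)G(s)\N\ff^{1/2-s}L(1-s,\overline\chi).
\]
This function is entire unless $\chi=1$, in which case it has simple poles at $s=1$ and $s=0$ only. Move the contour to $\mathrm{Re}\,s=-c$.
\end{proof}

The next lemma bounds a sum of Gauss sums by character sums in which no Gauss sum appears.

\begin{lemma}\label{lem:key}
Let $Q\ge X\ge2$ and $0<c\le2$. Let $a$ be a complex function supported on squarefree ideals of $\I$ that have norm at most $2X$ and lie in a single class of $R$. For $\fe,\fd\in\I$ and an integral ideal $\fk$, put
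\[
P_{\fe,\fd}(s;\fk)=\sum_{\fb:\ \fd\mid\fb}a(\fe\fb)\N\fb^{1/2-s}\chi_\fb(\fk).
\]
Then
\[
\Big|\sum_\fa a(\fa)g(\fa)\Big|^2\ll\frac{\log Q}{Q^{1/n}}\big(Q\|a\|_2^2+\mathcal{R}\big),
\]
where
\[
\mathcal{R}=\sum_{\fe,\fd\in\I}\ \sum_{\fl\mid\fe}\Big(\frac{\N\fl}{Q}\Big)^c\int_{-\infty}^\infty e^{-|\tau|}\sum_\fu\frac{|P_{\fe,\fd}(-c+i\tau;\fu\fe^2\fl^{-1})|^2}{\N\fu^{1+c}}\,d\tau
\]
and $\fu$ runs over all nonzero integral ideals. The implied constant is independent of $c$.
\end{lemma}

\begin{proof}
Define
\[
F(\fh)=\sum_\fa a(\fa)g(\fa)\overline{\chi_\fa(\fh)},\qquad\Sigma=\sum_\fh e^{-\N\fh/Q}|F(\fh)|^2.
\]
We wish to bound $F(1)$.

\textbf{Step 1: the $n$-th powers.} Let $\mathcal{P}$ be the set of primes outside $S$ with $Q^{1/n}<\N\fp\le CQ^{1/n}$. We fix $C=C(K,S)$ so large that $|\mathcal{P}|\gg Q^{1/n}/\log Q$ for all $Q\ge2$. For $\fp\in\mathcal{P}$, the value $\chi_\fa(\fp^n)$ is $1$ if $\fp\nmid\fa$ and $0$ otherwise. Thus
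\[
|F(1)|\le|F(\fp^n)|+\sum_{\fp\mid\fa}|a(\fa)|.
\]
An ideal of norm at most $2X\le Q^2$ has at most $2n$ prime factors in $\mathcal{P}$. Also $e^{-\N\fp^n/Q}\ge e^{-C^n}$, and $\|a\|_1^2\ll Q\|a\|_2^2$. Averaging over $\fp$ and using Cauchy--Schwarz, we obtain
\[
|F(1)|^2\ll\frac{\Sigma}{|\mathcal{P}|}+\frac{\|a\|_1^2}{|\mathcal{P}|^2}\ll\frac{\log Q}{Q^{1/n}}\big(\Sigma+Q\|a\|_2^2\big).
\]
It remains to show that $\Sigma\ll Q\|a\|_2^2+\mathcal{R}$.

\textbf{Step 2: Poisson summation.} Expand the square in $\Sigma$ as a sum over $\fa_1,\fa_2$. Write $\fa_i=\fe\fb_i$ with $\fe=(\fa_1,\fa_2)$. Then $\fe,\fb_1,\fb_2$ are squarefree and pairwise coprime, and $[\fb_1]=[\fb_2]$ is determined by $\fe$. By Lemma \ref{lem:gauss}, the character $\chi=\overline{\chi_{\fb_1}}\chi_{\fb_2}$ is primitive of conductor $\fb_1\fb_2$, and
\[
W(\chi)=\nu_\fe\,\overline{g(\fb_1)}g(\fb_2),
\]
where $\nu_\fe$ has modulus one and depends only on $\fe$. Apply \eqref{eq:twisted} and (c) to $g(\fa_1)$ and $g(\fa_2)$. The two reciprocity factors cancel because $[\fb_1]=[\fb_2]$. Therefore
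\begin{equation}\label{eq:cancel}
g(\fa_1)\overline{g(\fa_2)}\,W(\chi)=\nu_\fe\,\overline{\chi}(\fe)^2.
\end{equation}
The sum over $\fh$ is
\[
\sum_{(\fh,\fe)=1}\chi(\fh)e^{-\N\fh/Q}=\sum_{\fl\mid\fe}\mu(\fl)\chi(\fl)\sum_\fh\chi(\fh)e^{-\N\fh\N\fl/Q},
\]
and we evaluate it by Lemma \ref{lem:poisson} with $Y=Q/\N\fl$.

The polar terms occur only when $\fa_1=\fa_2=\fe$. They contribute
\[
\sum_\fe|a(\fe)|^2\sum_{\fl\mid\fe}\mu(\fl)\Big(\frac{c_1Q}{\N\fl}+c_0\Big)\ll Q\|a\|_2^2.
\]
By \eqref{eq:cancel}, the integrals contribute
\[
\sum_\fe\nu_\fe\sum_{\fl\mid\fe}\frac{\mu(\fl)}{2\pi i}\int_{(-c)}G(s)\Big(\frac Q{\N\fl}\Big)^s\sum_\fu\frac{E_\fe(s;\fu\fe^2\fl^{-1})}{\N\fu^{1-s}}\,ds,
\]
where
\[
E_\fe(s;\fk)=\sum_{(\fb_1,\fb_2)=1}a(\fe\fb_1)\overline{a(\fe\fb_2)}\,\N(\fb_1\fb_2)^{1/2-s}\chi_{\fb_1}(\fk)\overline{\chi_{\fb_2}(\fk)}.
\]

\textbf{Step 3: separating the variables.} Detecting $(\fb_1,\fb_2)=1$ by M\"obius inversion gives
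\[
E_\fe(s;\fk)=\sum_\fd\mu(\fd)P_{\fe,\fd}(s;\fk)\overline{P_{\fe,\fd}(\bar s;\fk)}.
\]
Now use $2|zw|\le|z|^2+|w|^2$, the symmetry $s\leftrightarrow\bar s$, and the bound for $G$. The integrals then contribute $O(\mathcal{R})$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}

We may assume that $\|V\|_B=1$ and that $\eps$ is small. Fix a class in $R$, and let $a(\fa)=\lambda(\fa)V(\N\fa/X)$ on this class and $a(\fa)=0$ elsewhere. Then $\|a\|_2^2\ll X$. It suffices to bound $\sum a(\fa)g(\fa)$. We apply Lemma \ref{lem:key} with
\begin{equation}\label{eq:choices}
c=\kappa+\eps,\qquad Q=(AX^{1+2\kappa})^{1/(1+\kappa)}\ge X.
\end{equation}

\subsection{The dual sums}
The sum $P_{\fe,\fd}$ vanishes unless $\fe\fd$ is squarefree and $\N\fe\fd\le2X$. Assume that this is so, and let $s=-c+i\tau$ and $Z=X/\N\fe\fd$. Write $\fb=\fd\fb'$. Then $\fb'$ is coprime to $\fe\fd$ and runs over a single class of $R$.

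Let $\fu'$ be the part of $\fu$ coprime to $S$. By (c), the value $\chi_{\fb'}(\fu\fe^2\fl^{-1})$ equals $\chi_{\fu'}(\fb')\chi_{\fe^2\fl^{-1}}(\fb')$ times a factor of modulus one that is independent of $\fb'$. Detecting the class of $\fb'$ by characters $\rho$ of $R$, we obtain
\[
|P_{\fe,\fd}(s;\fu\fe^2\fl^{-1})|\le|\lambda(\fe)\lambda(\fd)|\Big(\frac X{\N\fe}\Big)^{1/2+c}\frac1{|R|}\sum_\rho\big|S_{\fu'}\big(Z;\,y^{1/2-s}V(y),\,\rho\chi_{\fe^2\fl^{-1}},\,\fe\fd\big)\big|.
\]
The character $\rho\chi_{\fe^2\fl^{-1}}$ has modulus $\fc\fe$ and order dividing $n$. The new weight has norm $O((1+|\tau|)^B)$.

Apply \eqref{eq:hyp} with $\fq=\fe$ to each dyadic range of $\fu'$. The sum over these ranges converges because $c=\kappa+\eps$, and so does the sum over the $S$-part of $\fu$. This yields
\begin{equation}\label{eq:dual}
\sum_\fu\frac{|P_{\fe,\fd}(s;\fu\fe^2\fl^{-1})|^2}{\N\fu^{1+c}}\ll A(1+|\tau|)^{2B}|\lambda(\fe)\lambda(\fd)|^2\Big(\frac X{\N\fe}\Big)^{1+2c}\frac{X}{\N\fe\fd}\,\N\fe^{1+\kappa}.
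\end{equation}

\subsection{Completion of the proof}
We have $\sum_{\fl\mid\fe}\N\fl^c\ll\N\fe^{c+\eps/2}$. Inserting \eqref{eq:dual} into the definition of $\mathcal{R}$ gives
\[
\mathcal{R}\ll\frac{AX^{2+2c}}{Q^c}\sum_\fe\frac{|\lambda(\fe)|^2}{\N\fe^{1+\eps/2}}\sum_{\N\fd\le2X}\frac{|\lambda(\fd)|^2}{\N\fd}\ll\frac{AX^{2+2\kappa+3\eps}}{Q^\kappa}=QX^{1+3\eps},
\]
where the last equality is \eqref{eq:choices}. By Lemma \ref{lem:key},
\[
\Big|\sum_\fa a(\fa)g(\fa)\Big|^2\ll Q^{1-1/n}X^{1+3\eps}\log Q.
\]
Since $Q^{1-1/n}=(AX^{1+2\kappa})^{2\vartheta}$ and $\eps$ is arbitrary, the theorem follows.\qed

\section{Short Sums over Primes}

It remains to prove \eqref{eq:shortprimes}. Let $3\le X<X'\le2X$, and put $\mathcal{L}=\log XT$. Let $a(\fp)=\xi(\fp)\N\fp^{-it}\log\N\fp$ for the primes of $\I$ with $X<\N\fp\le X'$ in a fixed class of $R$, and let $a$ vanish elsewhere. Then $\|a\|_2^2\ll X\log X$.

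We apply Lemma \ref{lem:key} with $Q=X$ and $c=1/\log X$. With this choice, $X^c=e$, and for $0\le j\le4$,
\begin{equation}\label{eq:logsum}
\sum_\fu\frac{(\log\N\fu)^j}{\N\fu^{1+c}}\ll(\log X)^{j+1}.
\end{equation}
Only two kinds of pairs $(\fe,\fd)$ contribute to $\mathcal{R}$.

\textbf{Case 1: $\fe=\fd=(1)$.} By (c) and orthogonality on $R$, the sum $P_{\fe,\fd}(s;\fu)$ is a bounded linear combination of sums over primes twisted by the characters $\xi\rho\chi_{\fu'}$. These characters are nonprincipal because $\xi^n$ is. By \eqref{eq:GRHprimes} and partial summation,
\[
P_{\fe,\fd}(-c+i\tau;\fu)\ll X\big(\mathcal{L}+\log\N\fu+\log(|\tau|+3)\big)^2.
\]
By \eqref{eq:logsum}, this case contributes $O(X^2\mathcal{L}^5)$.

\textbf{Case 2: $\fe\fd$ is a prime in the support of $a$.} Here $P_{\fe,\fd}$ has one term, so $|P_{\fe,\fd}|^2\ll X(\log X)^2$. There are $O(X/\log X)$ such pairs. By \eqref{eq:logsum}, they contribute $O(X^2\mathcal{L}^2)$.

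Lemma \ref{lem:key} now gives
\[
\Big|\sum_\fp a(\fp)g(\fp)\Big|^2\ll X^{2-1/n}\mathcal{L}^6.
\]
Summing over the classes of $R$ and over dyadic ranges proves \eqref{eq:shortprimes}. This completes the proof of Theorem \ref{thm:ERH}.\qed

\appendix
\section{Gauss sums as root numbers}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Write $\epsilon(\chi_v)=\epsilon(\frac12,\chi_v,\psi_v)$. We use the following facts from \cite[Section 3]{Tate}. The global root number is the product of the local ones, and the trivial local character has root number $1$. For $\fp\notin S$ the character $\psi_\fp$ is unramified. If $\chi_\fp$ is unitary with conductor exponent $k$, and $\omega_\fp$ is unitary and unramified, then
\begin{equation}\label{eq:local}
\epsilon(\chi_\fp\omega_\fp)=\omega_\fp(\varpi_\fp)^k\epsilon(\chi_\fp),\qquad\epsilon(\overline{\chi_\fp})=\chi_\fp(-1)\overline{\epsilon(\chi_\fp)},
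\end{equation}
where $\varpi_\fp$ is a uniformizer.

Both sides of \eqref{eq:twisted} vanish unless $\fa$ and $\fb$ are squarefree and coprime. In that case, at a prime $\fp\mid\fa$, the character $\chi_{\fa,\fp}$ has conductor exponent $1$ and $\chi_{\fb,\fp}$ is unramified. So $\epsilon(\chi_{\fa\fb,\fp})=\chi_\fb(\fp)\epsilon(\chi_{\fa,\fp})$ by \eqref{eq:local}. The primes dividing $\fb$ are treated symmetrically, and \eqref{eq:twisted} follows.

Suppose further that $[\fa]=[\fb]$. By (b), the character $\overline{\chi_\fa}\chi_\fb$ is locally trivial at infinity and at each prime in $S$. By (a), its conductor is $\fa\fb$. It takes the value $1$ at the primes in $S$, in agreement with our convention. By \eqref{eq:local}, its root number is
\[
\overline{g(\fa)}g(\fb)\cdot\chi_\fb(\fa)\overline{\chi_\fa(\fb)}\cdot\prod_{\fp\mid\fa}\chi_{\fa,\fp}(-1).
\]
The middle factor equals $\overline{\omega([\fa],[\fa])}$ by (c). Since $\chi_\fa$ is trivial on $K^\times$, the last factor equals $\prod_{\fp\in S}\chi_{\fa,\fp}(-1)$, which depends only on $[\fa]$ by (b).
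\end{proof}

\begin{thebibliography}{99}
\bibitem{ERH1} \emph{An alternative proof of the extended Riemann hypothesis for Dedekind zeta functions}, preprint, arXiv:2612.21460.
\bibitem{Banks} W. D. Banks, \emph{The Alp\"oge--Claude proof of the Riemann hypothesis}, arXiv:2612.09198.
\bibitem{BGL} V. Blomer, L. Goldmakher and B. Louvel, \emph{$L$-functions with $n$-th-order twists}, Int. Math. Res. Not. IMRN (2014), 1925--1955.
\bibitem{BFH} B. Brubaker, S. Friedberg and J. Hoffstein, \emph{Cubic twists of $\GL(2)$ automorphic $L$-functions}, Invent. Math. 160 (2005), 31--58.
\bibitem{BH} C. J. Bushnell and G. Henniart, \emph{An upper bound on conductors for pairs}, J. Number Theory 65 (1997), 183--196.
\bibitem{DR} A. Dunn and M. Radziwi\l\l, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, Ann. of Math. 200 (2024), 967--1057.
\bibitem{dF} A. de Faveri, \emph{Optimal large sieve for fixed order characters}, arXiv:2610.04045.
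\bibitem{FF} B. Fisher and S. Friedberg, \emph{Double Dirichlet series over function fields}, Compos. Math. 140 (2004), 613--630.
\bibitem{Ford} K. Ford, \emph{Vinogradov's integral and bounds for the Riemann zeta function}, Proc. London Math. Soc. 85 (2002), 565--633.
\bibitem{FHL} S. Friedberg, J. Hoffstein and D. Lieman, \emph{Double Dirichlet series and the $n$-th order twists of Hecke $L$-series}, Math. Ann. 327 (2003), 315--338.
\bibitem{GL} L. Goldmakher and B. Louvel, \emph{A quadratic large sieve inequality over number fields}, Math. Proc. Cambridge Philos. Soc. 154 (2013), 193--212.
\bibitem{Harcos} G. Harcos, \emph{Uniform approximate functional equation for principal $L$-functions}, Int. Math. Res. Not. (2002), 923--932; erratum, ibid. (2004), 659--660.
\bibitem{HB00} D. R. Heath-Brown, \emph{Kummer's conjecture for cubic Gauss sums}, Israel J. Math. 120 (2000), 97--124.
\bibitem{HBP} D. R. Heath-Brown and S. J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. Reine Angew. Math. 310 (1979), 111--130.
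\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{JS} H. Jacquet and J. A. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981), 499--558.
\bibitem{KP} D. A. Kazhdan and S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984), 35--142.
\bibitem{Khale} T. Khale, \emph{An explicit Vinogradov--Korobov zero-free region for Dirichlet $L$-functions}, arXiv:2210.06457.
\bibitem{Kor} N. M. Korobov, \emph{Estimates of trigonometric sums and their applications}, Uspekhi Mat. Nauk 13 (1958), 185--192.
\bibitem{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024), 697--733.
\bibitem{OAI} OpenAI, \emph{The quasi-Riemann hypothesis}, preprints of 30 September and 5 October 2026.
\bibitem{Pat} S. J. Patterson, \emph{The distribution of general Gauss sums and similar arithmetic functions at prime arguments}, Proc. London Math. Soc. 54 (1987), 193--215.
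\bibitem{Sono} K. Sono, \emph{Criteria for the quasi-Riemann hypothesis for automorphic $L$-functions}, arXiv:2612.41354.
\bibitem{Tate} J. Tate, \emph{Number theoretic background}, Proc. Sympos. Pure Math. 33, Part 2 (1979), 3--26.
\bibitem{Thorner} J. Thorner, \emph{Power sums and Siegel-type zero-free regions for $L$-functions}, arXiv:2608.12257.
\bibitem{ERH2} \emph{Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications}, preprint, arXiv:2612.28560.
\bibitem{Vin} I. M. Vinogradov, \emph{A new estimate of the function $\zeta(1+it)$}, Izv. Akad. Nauk SSSR Ser. Mat. 22 (1958), 161--164.
\end{thebibliography}
\end{document}
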